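\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\be}{\mathbf e}
\newcommand{\bd}{\mathbf d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
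\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\lj}{lj}

\title{The Cohen--Lenstra--Gerth heuristics for Artin--Schreier extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Let $K$ be a global function field of characteristic $p$.
  We prove that, as $L$ runs over the cyclic extensions of degree $p$ of $K$ of large genus, the module $(1-\sigma)\Cl(L)[p^\infty]$ follows the Cohen--Lenstra distribution over $\Z_p[\zeta_p]$.
  This is the wildly ramified counterpart of Gerth's conjecture, which is known over $\Q$ by work of Smith and of Koymans and Pagano.
  The constant field is fixed and arbitrary, and the error term saves a power of the genus.
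  As an application, we determine the distribution of $2\Jac(Y)(\F_q)[2^\infty]$ for hyperelliptic curves $Y$ over a finite field of characteristic $2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $K$ is a global function field of characteristic $p$, with constant field $\F_q$ and genus $g_K$, and $T$ is a set of $u\geq0$ places of $K$.
For a finite extension $L|K$, let $\Cl_T(L)$ be the quotient of the divisor class group $\Pic(L)$ by the classes of the places above $T$.
When $L|K$ is cyclic of degree $p$, with Galois group generated by $\sigma$, we put
\[
  \cC_T(L):=(1-\sigma)\bigl(\Cl_T(L)\otimes\Z_p\bigr).
\]
Letting a primitive $p$-th root of unity $\zeta$ act as $\sigma$ makes $\cC_T(L)$ a finite module over the discrete valuation ring $R:=\Z_p[\zeta]$, whose uniformizer is $\pi:=1-\zeta$.
Its isomorphism class does not depend on $\sigma$.
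The \emph{Cohen--Lenstra measure} with parameter $u$ is the probability measure on isomorphism classes of finite $R$-modules given by
\[
  \mu_u(A):=\frac{1}{|A|^u\,|\Aut_R A|}\prod_{i>u}(1-p^{-i}).
\]

\medskip

By genus theory, the $p$-rank of the class group of a cyclic extension of degree $p$ grows with the number of ramified places.
Gerth predicted, over $\Q$, that the Cohen--Lenstra heuristics are restored once the class group is multiplied by $1-\sigma$.
We prove this in the situation where the degree of the extension, the prime under study and the characteristic are all equal:

\begin{theorem}\label{thm:main}
  Let $X$ be a large integer, which we assume to be even when $p=2$.
  Let $\cF_T(X)$ be the set of cyclic extensions $L|K$ of degree $p$ whose conductor has degree $X$ and in which all places of $T$ split.
  Then $\cF_T(X)$ is nonempty, and
  \[
    \sum_A\left|\frac{|\{L\in\cF_T(X)\mid \cC_T(L)\simeq A\}|}{|\cF_T(X)|}-\mu_u(A)\right|
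    =O\bigl(X^{-1/10}\log X\bigr),
  \]
  where $A$ runs over the isomorphism classes of finite $R$-modules.
  The implied constant depends only on $K$ and $T$.
\end{theorem}

Since $2g_L-2=p(2g_K-2)+(p-1)X$, fixing $X$ amounts to fixing the genus of $L$, or the degree of its discriminant.
There is no hypothesis on $p$, on $q$, or on the class number of $K$.
For $K=\F_q(t)$, the choices $T=\emptyset$ and $T=\{\infty\}$ correspond to imaginary and to real fields, respectively.
When $T=\emptyset$, one may replace $\Pic(L)$ by $\Pic^0(L)$ (Corollary~\ref{cor:pic0}).
In characteristic $2$, this gives the following:

\begin{theorem}\label{thm:hyperelliptic}
  Fix a power $q$ of $2$.
  Let $Y$ be a random hyperelliptic curve of genus $g\geq2$ over $\F_q$, each isomorphism class being weighted by $1/|\Aut Y|$.
  For every finite abelian $2$-group $A$, we have
  \[
    \PP\bigl(2\Jac(Y)(\F_q)[2^\infty]\simeq A\bigr)
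    =\frac1{|\Aut A|}\prod_{i\geq1}(1-2^{-i})+O\bigl(g^{-1/10}\log g\bigr).
  \]
\end{theorem}

For instance, the probability that $\Jac(Y)$ has no rational point of order $4$ tends to $0.2887\ldots$

\subsection{Relation with previous results}

Over $\Q$, the conjecture is Gerth's extension \cite{Ger84,Ger86} of the heuristics of \cite{CL84}.
For quadratic fields, Fouvry and Kl\"uners \cite{FK07} proved it for the $4$-rank, and Smith \cite{Smi17} treated the whole $2$-part in the imaginary case.
For cyclic fields of odd prime degree, it was proved by Koymans and Pagano \cite{KP22} under GRH, and by Smith \cite{Smi22} unconditionally and over many base number fields.

Over function fields, the corresponding results concern tame covers.
In odd characteristic, the distribution of $4$-ranks was found by Bae and Jung \cite{BJ12} and by Gorokhovsky and Liu \cite{GL26}, and Smith's method is used by Koymans, Pagano and Shusterman \cite{KPS26}.
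Yuan Liu \cite{Liu24} computes weighted moments as $q\to\infty$.
The topological methods of \cite{EVW16,LL24} apply to primes other than the characteristic, and need $q$ to be large.
As Ellenberg observes in \cite[\S2]{Ell26}, little is known about $p$-parts of class groups in characteristic $p$.

For Artin--Schreier extensions of $\F_q(t)$, Hu and Li \cite{HL09} developed genus theory and expressed the dimension of $\cC_T(L)/\pi\cC_T(L)$ through a R\'edei matrix; see also \cite{BHJ12}.
Yoo and Lee \cite{YL24} constructed infinite families in which the next graded piece is prescribed as well.
These works do not go beyond $\cC_T(L)/\pi^2\cC_T(L)$.
To our knowledge, the distribution of the whole module was not known for any $p$ and any $K$.

\subsection{Strategy of proof}

Call a place \emph{large} if its degree is at least $X^{1/5}$, and \emph{small} otherwise.
The \emph{shape} of an $\F_p$-valued Galois character with conductor of degree $X$ records its restrictions to inertia at the small places, together with the degrees and the ramification jumps of the large ramified places.
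Almost all characters have a \emph{typical} shape (Definition~\ref{def:typical}), and we deduce Theorem~\ref{thm:main} from a statement about one shape at a time:

\begin{theorem}\label{thm:shape}
  Fix a typical shape.
  Let $L$ be cut out by a character chosen uniformly among those which have this shape and are split at $T$.
  Then $\sum_A|\PP(\cC_T(L)\simeq A)-\mu_u(A)|=O(X^{-1/10}\log X)$.
\end{theorem}

In characteristic $p$, the Galois group of the maximal $p$-extension of $K$ is a free pro-$p$ group, and it has a basis which consists, up to finitely many elements, of inertia elements.
Using such a basis, we attach to a character $\chi$ a matrix $M(\chi)$ over $R$ whose cokernel is $\cC_T(L)$.
Its reduction modulo $\pi$ is a R\'edei matrix.
No embedding problem is obstructed, so the entries of $M(\chi)$ are defined for all $\chi$ and to all orders, whether or not the symbols of lower order vanish.

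Modulo $\pi^k$, these entries are polynomials of degree $k$ in the local components of $\chi$.
We difference them in $k$ large places by the Cauchy--Schwarz inequality.
What remains is an iterated integral of $k$ characters, evaluated at Frobenius elements, and it equidistributes when one further large place varies.
To apply the Chebotarev density theorem there, we need a bound on the wild ramification of the iterated integral.
We obtain it by adapting the basis to the ramification filtration.

The idea of taking iterated differences over a product of sets of primes, and of then varying one more prime, is Smith's \cite{Smi17}.
The description of $p$-covers by local data goes back to Harbater \cite{Har80}; it is close to Koch's presentations \cite{Koc02} and to the parametrization of nilpotent extensions in \cite{KP23}.
The separation of small and large places in Section~\ref{sn:linear} is similar to that in \cite{GL26}.

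\subsection{Organization of the paper}

Section~\ref{sn:prelim} constructs the bases and proves the ramification bound.
In Section~\ref{sn:presentation}, we define the matrix $M(\chi)$.
In Section~\ref{sn:shapes}, we show that most shapes are typical and set up a random model.
We study $M(\chi)$ modulo $\pi$ in Section~\ref{sn:linear} and modulo higher powers of $\pi$ in Section~\ref{sn:higher}, where Theorems~\ref{thm:shape} and~\ref{thm:main} are proved.
Section~\ref{sn:jacobians} contains the proof of Theorem~\ref{thm:hyperelliptic}.

\subsection{Terminology and notation}

Let $\Gamma$ and $\Gamma_v$ be the Galois groups of the maximal $p$-extensions of $K$ and of its completion $K_v$.
Homomorphisms and cocycles are continuous, and a \emph{character} of one of these groups is a homomorphism to $\F_p$.
A \emph{marking} at $v$ is a map $\Gamma_v\to\Gamma$ induced by an embedding of separable closures; it is unique up to conjugation.
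Once markings are chosen, we regard elements of $\Gamma_v$ as elements of $\Gamma$.

We write $\Gamma_v^x$ for the ramification groups in the upper numbering.
The \emph{last jump} of a homomorphism $\rho$ from $\Gamma_v$ to a finite group is $\lj\rho:=\inf\{x\geq0\mid\rho(\Gamma_v^x)=1\}$.
A character of $\Gamma$ with last jump $m_v$ at $v$ has a conductor of degree $\sum_{m_v>0}(m_v+1)\deg v$.
We put $Q_v:=q^{\deg v}$, and we fix a Frobenius element $\phi_v\in\Gamma_v$.

The \emph{cokernel} of a matrix is the quotient of the free module on its columns by the span of its rows.
A bar over a matrix with entries in $R$ denotes reduction modulo $\pi$.
We fix a nontrivial homomorphism $\be\colon\F_p\to\mathbb C^\times$.
Distances between probability laws are $\ell^1$-distances.
Implied constants depend only on $K$ and $T$, and $X$ is large in terms of these.

\section{Preliminaries}\label{sn:prelim}

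\subsection{Local characters}

Let $\wp(x):=x^p-x$.
Artin--Schreier theory identifies the characters of $\Gamma$ and of $\Gamma_v$ with $K/\wp(K)$ and $K_v/\wp(K_v)$.
An element $f\in\cO_v$ gives an unramified character, whose value at $\phi_v$ is the trace to $\F_p$ of the residue class of $f$.
The group of characters of $\Gamma_v$ modulo the unramified ones is
\[
  V_v:=K_v/(\cO_v+\wp(K_v)).
\]
The last jump of a class is the least pole order of a representative, and it is zero or prime to $p$.
The subspace $V_v^{\leq m}$ of classes with last jump at most $m$ has $Q_v^{m-\lfloor m/p\rfloor}$ elements.
For $m\geq1$ prime to $p$, the set $V_v^m$ of classes with last jump $m$ has $(1-Q_v^{-1})|V_v^{\leq m}|$ elements.

An element of $V_v^{\leq m}$ vanishes on $\Gamma_v^m$ if and only if it lies in $V_v^{\leq m-1}$.
For each $m\geq1$, we may therefore choose a finite set $B_{v,m}\subset\Gamma_v^m$ which gives a basis of the dual of $V_v^{\leq m}/V_v^{\leq m-1}$.
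Put $B_v:=\bigsqcup_mB_{v,m}$.
By triangularity, evaluation identifies $V_v$ with the space of finitely supported maps $B_v\to\F_p$, and
\begin{equation}\label{eq:adapted}
  V_v^{\leq m}=\{\eta\in V_v\mid \eta\text{ vanishes on }B_{v,m'}\text{ for all }m'>m\}.
\end{equation}

\subsection{Bases}

Let $\Pi$ be $\Gamma$ or $\Gamma_v$.
We call a family $B$ of elements of $\Pi$ a \emph{basis} if every homomorphism from $\Pi$ to a finite $p$-group kills almost all members of $B$, and if evaluation identifies the characters of $\Pi$ with the finitely supported maps $B\to\F_p$.

\begin{lemma}\label{lem:basis}
  A basis $B$ generates $\Pi$ topologically.
  For every finite $p$-group $G$, every finitely supported map $B\to G$ extends uniquely to a homomorphism $\Pi\to G$.
\end{lemma}

\begin{proof}
  A proper closed subgroup of a pro-$p$ group lies in the kernel of a nonzero character, which gives the first claim and the uniqueness.
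  For the existence, we use induction on $|G|$.
  Choose a central subgroup $\F_p\subseteq G$ and extend the induced map $B\to G/\F_p$.
  The resulting homomorphism lifts to $G$, since $H^2(\Pi,\F_p)=0$ in characteristic $p$ \cite[Chap.~VI, \S1]{NSW}.
  On $B$, the lift differs from the given map by a finitely supported map to $\F_p$, and we correct it by the corresponding character.
\end{proof}

The family $\{\phi_v\}\sqcup B_v$ is a basis of $\Gamma_v$.
In particular, a homomorphism from $\Gamma_v$ to a finite $p$-group is unramified if and only if it kills $B_v$.

Define $h$ by $\dim_{\F_p}\Pic(K)/p=h+1$.
Let $Z$ be a set of $h+1$ places whose classes form a basis of $\Pic(K)/p$, and let $v_0\notin Z$ be another place.

\begin{lemma}\label{lem:global-basis}
  There is a set $B^*\subseteq\bigcup_{m\leq2g_K}B_{v_0,m}$ of size $h$ such that, for any choice of markings,
  \[
    B:=\{\phi_z\mid z\in Z\}\sqcup\Bigl(\bigsqcup_vB_v\setminus B^*\Bigr)
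  \]
  is a basis of $\Gamma$.
\end{lemma}

\begin{proof}
  Let $H$ be the group $H^1(\cO)$ of the curve attached to $K$.
  Apply the snake lemma to $\wp$ acting on $0\to K/\F_q\to\bigoplus_vK_v/\cO_v\to H\to0$.
  As $\wp$ is injective on the middle term, we get
  \[
    0\to H[\wp]\to K/(\F_q+\wp(K))\to\bigoplus_vV_v\to H/\wp(H)\to0.
  \]
  By class field theory, the unramified characters form the dual of $\Pic(K)/p$, so $\dim H[\wp]=h$.
  Since $H$ is finite, also $\dim H/\wp(H)=h$.
  By Riemann--Roch, $V_{v_0}^{\leq2g_K}$ surjects onto $H/\wp(H)$.
  Using \eqref{eq:adapted}, choose $B^*$ such that the maps supported on $B^*$ go isomorphically to $H/\wp(H)$.
  They then form a complement to the image of $\Hom(\Gamma,\F_p)$ in $\bigoplus_vV_v$.
  Hence the values of a character on $\bigsqcup_vB_v\setminus B^*$ can be prescribed freely, and determine it up to an unramified character.
  The latter is determined by its values at the $\phi_z$, which are arbitrary.
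  Finally, a homomorphism to a finite group is unramified at almost all places and has finite last jumps, so it kills almost all members of $B$.
\end{proof}

For $v\neq v_0$ and $\eta\in V_v$, let $\tilde\eta$ be the character of $\Gamma$ which agrees with $\eta$ on $B_v$ and vanishes on the rest of $B$.
For $z\in Z$, let $\delta_z$ be the unramified character with $\delta_z(\phi_{z'})=\one_{z=z'}$ for $z'\in Z$.
These characters do not depend on the markings.
The degree modulo $p$ is the character $\sum_z\deg(z)\delta_z$.

\subsection{Last jumps of lifts}

We next bound the ramification of a homomorphism in terms of its values on $B_v$.
The device of comparing a lift, through a central twist, with a lift of small last jump is used by Gundlach and Seguin \cite[\S4.1]{GS26}.

\begin{lemma}\label{lem:jump}
  Let $G$ be a finite $p$-group and $m\geq0$.
  If $\rho\colon\Gamma_v\to G$ kills $B_{v,m'}$ for all $m'>m$, then $\lj\rho+1\leq|G|^2(m+1)$.
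\end{lemma}

\begin{proof}
  We use induction on $|G|$, the case $G=1$ being clear.
  Choose a central subgroup $\F_p\subseteq G$, and let $\bar\rho$ be the reduction of $\rho$ modulo $\F_p$.
  Then $\lj\bar\rho+1\leq y:=p^{-2}|G|^2(m+1)$.
  It suffices to find a lift $\rho_0$ of $\bar\rho$ with $\lj\rho_0+1\leq(p+2)y$.
  Indeed, $\rho=\delta\cdot\rho_0$ for a character $\delta$, which kills $B_{v,m'}$ whenever $m'+1>(p+2)y$.
  By \eqref{eq:adapted}, we get $\lj\rho+1\leq(p+2)y\leq p^2y$.

  Let $E|K_v$ be cut out by $\bar\rho$, with group $H$ and ramification index $e$, and let $\nu$ extend the normalized valuation of $K_v$.
  The different has valuation $\int_{-1}^\infty(1-|H^x|^{-1})\,dx\leq y$ by \cite[Chap.~IV]{Ser79}.
  So there is a $t\in E$ of trace $1$ with $\nu(t)\geq-y$.
  Choose a set-theoretic section $s\colon H\to G$ with $s(1)=1$, and write $s(\tau)s(\tau')=c(\tau,\tau')s(\tau\tau')$ with $c(\tau,\tau')\in\F_p$.
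  Put
  \[
    \varepsilon(\tau):=\sum_{\tau'\in H}c(\tau,\tau')\,\tau\tau'(t),
    \qquad
    f:=-\sum_{\tau\in H}\wp(\varepsilon(\tau))\,\tau(t).
  \]
  The cocycle identity for $c$ gives $\varepsilon(\tau)+\tau\varepsilon(\tau')-\varepsilon(\tau\tau')=c(\tau,\tau')$.
  Therefore $\wp\circ\varepsilon$ is a $1$-cocycle, and $\tau(f)-f=\wp(\varepsilon(\tau))$.
  If $\wp(\xi)=f$, then $\omega(\gamma):=\gamma(\xi)-\xi-\varepsilon(\bar\rho(\gamma))$ lies in $\F_p$ and satisfies
  \[
    \omega(\gamma\gamma')=\omega(\gamma)+\omega(\gamma')+c(\bar\rho(\gamma),\bar\rho(\gamma')).
  \]
  Thus $\rho_0:=\omega\cdot(s\circ\bar\rho)$ is a lift of $\bar\rho$.

  Over $E$, this lift is the Artin--Schreier character of $f$.
  Since $\nu(f)\geq-(p+1)y$, its last jump over $E$ is at most $e(p+1)y$.
  For $x>y-1$, the group $\Gamma_v^x$ is the ramification group of $E$ of index $\psi_{E|K_v}(x)\geq e(x-y+1)$.
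  Hence $\rho_0$ kills $\Gamma_v^x$ for $x>(p+2)y-1$.
\end{proof}

\subsection{The Chebotarev density theorem}

\begin{lemma}\label{lem:cheb}
  Let $\rho\colon\Gamma\to G$ be a surjection onto a finite $p$-group, cutting out a field with constant field $\F_q$.
  Let $Y\geq1$ be an upper bound for $\sum_{v\textnormal{ ramified}}(\lj(\rho|_{\Gamma_v})+1)\deg v$.
  Let $\fp$ be uniformly random among the places of a large degree $d$, outside a set of at most $Y$ places containing the ramified ones.
  Let $\tau\in\Gamma$ be Haar random and independent of $\fp$.
  Then the law of $\rho(\tau\phi_\fp\tau^{-1})$ is within $O(|G|Yq^{-d/2})$ of the uniform law on $G$.
\end{lemma}

\begin{proof}
  By Riemann--Hurwitz, the field cut out by $\rho$ has genus $g=O(|G|Y)$.
  By \cite[Proposition~6.4.8]{FJ08}, the number of unramified places of degree $d$ with Frobenius in a conjugacy class $C$ is
  \[
    \frac{|C|}{|G|}\cdot\frac{q^d+O\bigl((|G|+g)q^{d/2}\bigr)}{d}.
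  \]
  The excluded places contribute $O(Ydq^{-d})$, and $\tau$ makes the law uniform on each class.
\end{proof}

\subsection{Random matrices}

The following computation is that of Friedman and Washington \cite{FW89}.

\begin{lemma}\label{lem:haar}
  Let $M'$ be a Haar random $N\times(N-u)$ matrix over $R$.
  The law of $\coker M'$ is within $O(p^{-N})$ of $\mu_u$, and $\PP(\pi^{k-1}\coker M'\neq0)\leq p^{1-k}$ for all $k\geq1$.
\end{lemma}

\begin{proof}
  Let $A$ be finite, with $r:=\dim A/\pi A\leq N-u$.
  The module $R^{N-u}$ has
  \[
    \frac{|A|^{N-u}}{|\Aut_RA|}\prod_{i=N-u-r+1}^{N-u}(1-p^{-i})
  \]
  submodules with quotient $A$, and the rows span a given one with probability $|A|^{-N}\prod_{i=u+1}^N(1-p^{-i})$.
  So $\PP(\coker M'\simeq A)=\mu_u(A)(1+O(p^{r-N}))$, which is also true for $r>N-u$.
  The expected number of surjections from $\coker M'$ to any finite module is at most $1$.
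  Applied to $R/\pi$, this gives $\sum_A\mu_u(A)|A/\pi A|\leq2$ by Fatou's lemma, whence the first claim.
  Applied to $R/\pi^k$, which has at least $p^{k-1}$ automorphisms, it gives the second.
\end{proof}

\section{A presentation of the class group}\label{sn:presentation}

In this section, $S$ is a set of $n\geq1$ places, and we assume that $S$, $T$, $Z$ and $\{v_0\}$ are pairwise disjoint.
We fix markings and a place $j_0\in S$.
We consider the characters
\begin{equation}\label{eq:chi}
  \chi=\sum_{j\in S}\tilde\chi_j+\sum_{z\in Z}\chi(\phi_z)\delta_z,\qquad\chi_j\in V_j.
\end{equation}
Define index sets
\[
  I^*:=B^*\sqcup T,\qquad I:=S\sqcup I^*,\qquad J:=(S\setminus\{j_0\})\sqcup Z,
\]
so that $|I|=n+h+u$ and $|J|=n+h$.
Put $\gamma_i:=\phi_i$ for $i\in S\cup T$, and $\gamma_i:=i$ for $i\in B^*$.
A character \eqref{eq:chi} is unramified outside $S$ and split at $T$ if and only if
\begin{equation}\label{eq:event}
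  \chi(\gamma_i)=0\quad\text{for all }i\in I^*.
\end{equation}
We do not impose this condition yet.

For $x\in\F_p$, let $[x]:=(1-\zeta^x)/\pi\in R$.
Then $[x+y]=[x]+\zeta^x[y]$ and $[x]\equiv x\bmod\pi$.
Let $A$ be a finite $R$-module and $\alpha\in A^J$, and set $\alpha_{j_0}:=0$.
By Lemma~\ref{lem:basis} for the group $A\rtimes\F_p$, there is a unique cocycle
\[
  c=c_{\chi,\alpha}\colon\Gamma\to A,\qquad c(\gamma\gamma')=c(\gamma)+\zeta^{\chi(\gamma)}c(\gamma'),
\]
which satisfies
\[
  c(\phi_z)=\alpha_z\quad(z\in Z),\qquad c(b)=[\chi(b)]\alpha_j\quad(j\in S,\ b\in B_j),
\]
and vanishes on the rest of $B$.
It is linear in $\alpha$ and functorial in $A$, so it is also defined for $A=R$ by passing to the limit.
We define $M(\chi)\in\Mat_{I\times J}(R)$ by
\begin{equation}\label{eq:matrix}
  (M(\chi)\alpha)_i:=
  \begin{cases}
    c_{\chi,\alpha}(\gamma_i)-[\chi(\gamma_i)]\alpha_i&\text{if }i\in S,\\
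    c_{\chi,\alpha}(\gamma_i)&\text{if }i\in I^*.
  \end{cases}
\end{equation}

\begin{proposition}\label{prop:presentation}
  Assume that $\chi_j\neq0$ for all $j\in S$ and that \eqref{eq:event} holds.
  Let $L$ be cut out by $\chi$.
  If every $T$-unit of $K$ which is a norm from $L$ is a $p$-th power, then $\cC_T(L)\simeq\coker M(\chi)$.
\end{proposition}

\begin{proof}
  Let $\sigma$ be the generator with $\chi(\sigma)=1$.
  Let $C:=\Cl_T(L)\otimes\Z_p$, and let $C'\subseteq C^\sigma$ be the submodule generated by the classes of $\sigma$-invariant divisors.
  We first show that $C'=C^\sigma$, so that $\cC_T(L)\simeq C/C'$.
  By flatness, we may argue in $\Cl_T(L)$.
  If the class of $\mathfrak a$ is invariant, then $(1-\sigma)\mathfrak a=\operatorname{div}x$ away from $T$ for some $x\in L^\times$.
  The norm of $x$ is a $T$-unit, hence equal to $\epsilon^p$ for a $T$-unit $\epsilon$ of $K$.
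  By Hilbert's Theorem~90, $x/\epsilon=y/\sigma(y)$ for some $y$, and $\mathfrak a-\operatorname{div}y$ is invariant away from $T$.

  The invariant divisors are generated by the places above $S$ and by the divisors coming from $K$.
  As $L|K$ is ramified, the norm $\Pic(L)\to\Pic(K)$ is surjective, so the latter generate $(1+\sigma+\dots+\sigma^{p-1})C$.
  Let $A$ be a finite $R$-module.
  By class field theory, $\Hom_R(C/C',A)$ is therefore the set of homomorphisms $\psi\colon\ker\chi\to A$ which are unramified everywhere, kill the decomposition groups above $S\cup T$, and satisfy $\psi(\tau\gamma\tau^{-1})=\zeta^{\chi(\tau)}\psi(\gamma)$ for $\tau\in\Gamma$.
  We claim that $\alpha\mapsto c_{\chi,\alpha}|_{\ker\chi}$ is a bijection from $\{\alpha\in A^J\mid M(\chi)\alpha=0\}$ to this set.

  Suppose that $M(\chi)\alpha=0$, and let $c:=c_{\chi,\alpha}$.
  For $i\in S$, the cocycles $c$ and $[\chi]\alpha_i$ agree on the basis $\{\phi_i\}\sqcup B_i$, hence on $\Gamma_i$.
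  So $c$ vanishes on $\Gamma_i\cap\ker\chi$, and on all of $\Gamma_{j_0}$.
  For $v\notin S$, the homomorphism $(c,\chi)$ kills $B_v$ and is thus unramified at $v$.
  For $v\in T$, it also kills $\phi_v$.
  Hence $c|_{\ker\chi}$ has the required properties.

  Conversely, let $\psi$ be given.
  Since $\Gamma=\ker\chi\cdot\Gamma_{j_0}$, the formula $c(\gamma\tau):=\psi(\gamma)$, for $\gamma\in\ker\chi$ and $\tau\in\Gamma_{j_0}$, defines the unique cocycle which extends $\psi$ and vanishes on $\Gamma_{j_0}$.
  For $i\in S$, its restriction to $\Gamma_i$ factors through $\chi$, so it equals $[\chi]\alpha_i$ for a unique $\alpha_i\in A$.
  It vanishes on $B_v$ for $v\notin S$, and on $\phi_v$ for $v\in T$.
  With $\alpha_z:=c(\phi_z)$, we get the unique $\alpha$ such that $c=c_{\chi,\alpha}$, and $M(\chi)\alpha=0$.

  Thus the finitely generated $R$-modules $C/C'$ and $\coker M(\chi)$ have equally many homomorphisms to each finite module $A$, so they are isomorphic.
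\end{proof}

\section{Shapes}\label{sn:shapes}

Put $D:=X^{1/5}$, so that the large places are those of degree at least $D$.
The places of $T$ are small.
A \emph{ramification datum} is an element $(\chi_v)\in\bigoplus_{v\notin T}V_v$ with $\sum_{\chi_v\neq0}(\lj\chi_v+1)\deg v=X$.
Its \emph{shape} consists of the $\chi_v$ for small $v$, and of the multiset of pairs $(\deg v,\lj\chi_v)$ for the large $v$ with $\chi_v\neq0$.
Let $s$ and $\ell$ be the numbers of small and of large places with $\chi_v\neq0$, and let $n:=s+\ell$.

\begin{definition}\label{def:typical}
  A shape is \emph{typical} if $\ell-s\geq\frac1{10}\log_2X$, if $n\leq p\log_2X$, and if the degree of at least one large ramified place is prime to $p$.
\end{definition}

\subsection{Most shapes are typical}

\begin{lemma}\label{lem:anatomy}
  There are $\asymp q^XX^{p-2}$ ramification data, and the proportion of them whose shape is not typical is $O(X^{-1/10})$.
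\end{lemma}

\begin{proof}
  For $m\geq1$ prime to $p$, put
  \[
    w(v,m):=Q_v^{-m-1}|V_v^m|=(1-Q_v^{-1})Q_v^{-1-\lfloor m/p\rfloor}.
  \]
  Given weights $t_d\in[0,2]$, define numbers $N_Y(t)$ by
  \[
    \sum_{Y\geq0}N_Y(t)y^Y=\prod_{v\notin T}\Bigl(1+t_{\deg v}\sum_mw(v,m)y^{(m+1)\deg v}\Bigr).
  \]
  Then $q^XN_X(t)$ is the sum over all ramification data of $\prod_{\chi_v\neq0}t_{\deg v}$.

  First take $t=1$ (compare \cite{Lag12}), and let $\zeta_K(x):=\prod_v(1-x^{\deg v})^{-1}$.
  The quotient of our series by $\prod_{e=2}^p\zeta_K(y^e/q)$ has Euler factors $1+O(Q_v^{-3/2})$ for $|y|\leq q^{1/(4p)}$.
  It is therefore holomorphic inside this disc, and it is positive at $y=1$.
  So the series has a pole of order $p-1$ at $y=1$, and its other poles in the disc are roots of unity and have order at most $\lfloor p/2\rfloor$.
  For odd $p$, we deduce that $N_X(1)\asymp X^{p-2}$.
  For $p=2$, the series is even and the same holds for even $X$.

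  For general $t$, we use the argument of \cite[Theorem~01]{HT88}.
  Write $X$ as the sum of the contributions $(m+1)\deg v$ of the ramified places, and remove one such place.
  This gives
  \[
    XN_X(t)\leq\sum_{Y=1}^XN_{X-Y}(t)\sum_{(m+1)\deg v=Y}2Yw(v,m).
  \]
  The inner sum is $O\bigl(\sum_m(m+1)q^{-\lfloor m/p\rfloor}\bigr)=O(1)$.
  We also have $\sum_mw(v,m)=(p-1)Q_v^{-1}+O(Q_v^{-2})$, so
  \[
    N_X(t)\ll\frac1X\prod_{\deg v\leq X}\Bigl(1+t_{\deg v}\sum_mw(v,m)\Bigr)
    \ll\frac1X\exp\Bigl((p-1)\sum_{d\leq X}\frac{t_d}d\Bigr).
  \]
  Taking $t_d=2$ for $d<D$ and $t_d=\frac12$ otherwise, we find that the mean of $2^{s-\ell}$ is $O(X^{-(p-1)/5})$.
  Taking $t_d=2$ for all $d$, we find that the mean of $2^n$ is $O(X^{p-1})$.
  Markov's inequality now handles the first two conditions.
  For the third, take $t_d=0$ if $d\geq D$ and $p\nmid d$, and $t_d=1$ otherwise.
  The proportion of failures is $O(X^{-4(p-1)^2/(5p)})=O(X^{-2/5})$.
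\end{proof}

\subsection{The random model}\label{subsn:model}

From now on, and until the end of the proof of Theorem~\ref{thm:shape}, we fix a typical shape.
Let $S_0$ be its set of small ramified places.
Write its multiset as $(d_j,m_j)_{j\in S_1}$ for an index set $S_1$ of size $\ell$.
Choose $j_0\in S_1$ with $p\nmid d_{j_0}$, and put $S_1':=S_1\setminus\{j_0\}$.

Each class in $\Pic(K)/p$ contains $\gg q^d/d$ places of degree $d$, for every large $d$ which is congruent to its degree modulo $p$.
We can therefore choose $Z$ and $v_0$ among the small places outside $S_0\cup T$.
We fix reference markings at all places, and arbitrary values $\chi(\phi_z)\in\F_p$ for $z\in Z$.
We then choose at random:
\begin{itemize}
  \item a uniform tuple of distinct places $(\fp_j)_{j\in S_1}$ with $\deg\fp_j=d_j$;
  \item independent Haar elements $\tau_j\in\Gamma$, by which we conjugate the markings at the $\fp_j$;
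  \item independent uniform elements $\chi_j\in V_{\fp_j}^{m_j}$.
\end{itemize}
We identify $j\in S_1$ with $\fp_j$, and put $S:=S_0\sqcup S_1$.
Formula \eqref{eq:chi} defines a random character $\chi$, and \eqref{eq:matrix} defines a random matrix $M:=M(\chi)$.
Its numbers of rows and columns are $O(\log X)$.

Let $\cE$ be the event \eqref{eq:event}.
The tuple $(\chi_j)_{j\in S}$ is a uniform ramification datum of the given shape.
Conditionally on $\cE$, the character $\chi$ is thus uniform among the characters which have the given shape, are split at $T$, and take the chosen values at the $\phi_z$.
The number of these characters is $\PP(\cE)$ times the number of ramification data of the given shape.

\section{The matrix modulo \texorpdfstring{$\pi$}{pi}}\label{sn:linear}

For $i\in I$, put $a_{ij}:=\tilde\chi_j(\gamma_i)$ if $j\in S\setminus\{i\}$, and $a_{iz}:=\delta_z(\gamma_i)$ if $z\in Z$.
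Modulo $\pi$, the cocycle $c_{\chi,\alpha}$ is the character $\sum_j\alpha_j\tilde\chi_j+\sum_z\alpha_z\delta_z$.
Hence $\bar M_{ij}=a_{ij}$ for $i\neq j$, and
\begin{equation}\label{eq:redei}
  \sum_{j\in S\setminus\{i\}}a_{ij}+\sum_{z\in Z}\chi(\phi_z)a_{iz}=
  \begin{cases}
    -\bar M_{ii}&\text{if }i\in S\setminus\{j_0\},\\
    \chi(\gamma_i)&\text{if }i\in I^*.
  \end{cases}
\end{equation}
If neither $i$ nor $j$ lies in $S_1$, then $a_{ij}$ is not random.
Let $\mathbf a$ be the family of all other $a_{ij}$, with $j\in S\cup Z$.
It takes values in the affine space $\mathcal A$ defined by the equations $\sum_z\deg(z)a_{iz}=d_i$ for $i\in S_1$.

\begin{proposition}\label{prop:linear}
  The law of $\mathbf a$ is within $O(q^{-D/3})$ of the uniform law on $\mathcal A$.
\end{proposition}

\begin{proof}
  We have $|\mathcal A|=\exp(O(\log^2X))$.
  By Fourier inversion, it suffices to show that $\EE\,\be(\sum W_{ij}a_{ij})\ll X^2q^{-D/2}$ for every linear form $\sum W_{ij}a_{ij}$ which is not constant on $\mathcal A$.

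  Suppose first that $W_{ij}\neq0$ for some $i$ and some $j\in S_1$.
  Condition on everything except $\fp_j$, $\tau_j$ and $\chi_j$.
  For a character $\psi$, put $\lambda(\psi):=\sum_{i\neq j}W_{ij}\psi(\gamma_i)$.
  The only terms which depend on $\chi_j$ add up to $\lambda(\tilde\chi_j)$.
  Call a possible value $\fp$ of $\fp_j$ \emph{exceptional} if $\lambda(\tilde\eta)=0$ for all $\eta\in V_\fp^{\leq1}$.
  If $\fp_j$ is not exceptional, then $\be(\lambda(\tilde\chi_j))$ sums to zero over $V_{\fp_j}^{\leq m_j}$, so its mean over $V_{\fp_j}^{m_j}$ is $O(q^{-D})$.
  It remains to show that there are $O(X)$ exceptional places.

  Let $\mathfrak n$ be the sum of the places in $Z\cup T\cup(S\setminus\{j\})$, which has degree $O(X)$.
  Let $P$ be a set of exceptional places of total degree greater than $\deg\mathfrak n+2g_K$.
  By Riemann--Roch, there is an $f\in K$ with at most simple poles on $P$, with any prescribed polar part of order at most $2g_K$ at $v_0$, with no other poles, and with any prescribed values at the places of $\mathfrak n$.
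  We can thus arrange that its character $\psi$ vanishes on the $\phi_z$ and on $B_{v_0}\setminus B^*$, and takes arbitrary values on the $\gamma_i$ with $i\neq j$.
  In particular, we can arrange that $\lambda(\psi)\neq0$.
  But $\psi=\sum_{\fp\in P}\tilde\psi_\fp$ with $\psi_\fp\in V_\fp^{\leq1}$, so $\lambda(\psi)=0$.
  Hence no such set $P$ exists.

  Suppose now that $W_{ij}=0$ whenever $j\in S_1$.
  The linear form is then $\sum_{i\in S_1}\psi_i(\phi_i)$, where
  \[
    \psi_i:=\sum_{j\in S_0}W_{ij}\tilde\chi_j+\sum_{z\in Z}W_{iz}\delta_z
  \]
  is not random and has a conductor of degree $O(X)$.
  The characters $\tilde\chi_j$ and $\delta_z$ are linearly independent, and the form is not constant on $\mathcal A$.
  So some $\psi_i$ is not a multiple of the degree character.
  We conclude by applying Lemma~\ref{lem:cheb} to $\psi_i$ and $\fp_i$, the other places being fixed.
\end{proof}

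\begin{definition}\label{def:good}
  A matrix $N\in\Mat_{I\times J}(\F_p)$ is \emph{good} if:
  \begin{enumerate}[label=(\alph*)]
    \item its rows indexed by $I\setminus S_1'$ are linearly independent;
    \item for every $i\in S_1'$, no nonzero $\alpha\in\F_p^J$ with $N\alpha=0$ is constant on $S_1'\setminus\{i\}$.
  \end{enumerate}
\end{definition}

\begin{proposition}\label{prop:redei}
  We have $\PP(\cE)=p^{-h-u}+O(q^{-D/3})$.
  Conditionally on $\cE$:
  \begin{enumerate}[label=(\roman*)]
    \item the matrix $\bar M$ is good with probability $1-O(X^{-1/10}\log X)$;
    \item the law of $\dim\coker\bar M$ is within $O(X^{-1/10})$ of the corresponding law for a uniform $(\ell-1)\times(\ell-1-u)$ matrix over $\F_p$;
    \item we have $\cC_T(L)\simeq\coker M$ with probability $1-O(X^{-1/10})$, where $L$ is cut out by $\chi$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  For all claims but (iii), Proposition~\ref{prop:linear} lets us assume that $\mathbf a$ is uniform on $\mathcal A$.
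  The entries $a_{ij_0}$ do not appear off the diagonal of $\bar M$.
  By \eqref{eq:redei}, the event $\cE$ prescribes $a_{ij_0}$ for $i\in I^*$, so it has probability $p^{-h-u}$.
  For $i\in S_1'$, the entry $a_{ij_0}$ makes $\bar M_{ii}$ uniform and independent of the rest of the row.
  Let $\bd\in\F_p^J$ be the nonzero vector with coordinates $\deg z$ on $Z$ and $0$ elsewhere.
  Conditionally on $\cE$, the rows of $\bar M$ are then independent, and:
  \begin{itemize}
    \item the row $i\in S_1$ is uniform on the affine hyperplane $\{x\mid x\cdot\bd=d_i\}$;
    \item the restriction of any row to the columns in $S_1'$ is uniform.
  \end{itemize}

  By the second property, the $s+h+u+1$ rows indexed by $I\setminus S_1'$ are linearly independent with probability $1-O(p^{s-\ell})$.
  Condition on these rows, assuming that they are linearly independent, and let $U$ be their span.
  As $p\nmid d_{j_0}$, the space $U$ is not orthogonal to $\bd$.
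  So the remaining $\ell-1$ rows are independent and uniform in $\F_p^J/U$, which has dimension $\ell-1-u$.
  Since $p^{s-\ell}\leq X^{-1/10}$, this proves (ii).

  At most $\ell p^{s+h+3}$ vectors $\alpha$ are constant on some $S_1'\setminus\{i\}$.
  If $\alpha$ is a nonzero multiple of $\bd$, then the row $j_0$ does not annihilate it.
  If $\alpha$ is not a multiple of $\bd$, then the rows in $S_1$ all annihilate it with probability $p^{-\ell}$.
  So condition (b) fails with probability $O(\ell p^{s-\ell})$, which proves (i).

  For (iii), fix representatives $\epsilon$ of the finitely many nontrivial classes of $T$-units modulo $p$-th powers.
  The differential $d\epsilon/\epsilon$ is nonzero, so it has no zero or pole at any large place.
  By Schmid's formula \cite[Chap.~XIV, \S5]{Ser79}, the local symbol of $f\in K_v$ and $\epsilon$ is $\Tr\Res_v(f\,d\epsilon/\epsilon)$.
  For large $v$, this is a linear form on $V_v$ which is nonzero on $V_v^{\leq1}$.
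  If $\epsilon$ is a norm from $L$, then these forms vanish at all $\chi_j$ with $j\in S_1$.
  Before conditioning on $\cE$, this has probability at most $(p^{-1}+O(q^{-D}))^\ell=O(p^{-\ell})$.
  As $\PP(\cE)\gg1$, we conclude by Proposition~\ref{prop:presentation}.
\end{proof}

\section{The matrix modulo higher powers of \texorpdfstring{$\pi$}{pi}}\label{sn:higher}

Put $k_0:=\lfloor\frac1{10}\log_2X\rfloor-2$, so that $k_0\leq\ell-2$ and $2^{k_0+1}\leq X^{1/10}$.
We fix an integer $k$ with $2\leq k\leq k_0$.

\subsection{Iterated integrals}

Let $j_1,\dots,j_k\in S_1'$ be distinct, and let $\eta_a\in V_{j_a}^{\leq m_{j_a}}$ for $1\leq a\leq k$.
For a word $w=b_1\cdots b_N$ in the elements of $B$, write $w_r:=b_1\cdots b_r$ and put
\begin{equation}\label{eq:theta}
  \theta_a(w):=\sum_{r=1}^N\tilde\eta_a(b_r)\prod_{a'\neq a}\tilde\eta_{a'}(w_{r-1})\in\F_p.
\end{equation}
Such words are dense in $\Gamma$, because a closed submonoid of a profinite group is a subgroup.
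At most one $\tilde\eta_a$ is nonzero on a given letter, so by telescoping
\begin{equation}\label{eq:telescope}
  \sum_a\theta_a=\prod_a\tilde\eta_a.
\end{equation}

\begin{lemma}\label{lem:theta}
  Each $\theta_a$ defines a locally constant function on $\Gamma$.
  For $i\in S_1\setminus\{j_1,\dots,j_k\}$, this function does not depend on $(\fp_i,\tau_i)$.
  If all $\eta_a$ are nonzero and $\beta\in\F_p^k$ satisfies $\beta_1\neq\beta_2$, then, with the other places and markings fixed,
  \[
    \EE_{\fp_i,\tau_i}\,\be\Bigl(\sum_a\beta_a\theta_a(\gamma_i)\Bigr)=O(q^{-D/3}).
  \]
\end{lemma}

\begin{proof}
  Let $\cP$ be the space of polynomials in $\F_p[x_1,\dots,x_k]$ of degree at most $1$ in each variable.
  Let $G:=\cP\rtimes\F_p^k$, with the law $(F,y)(F',y')=(F+F'(\cdot+y),\,y+y')$.
  Its order is $p^{2^k+k}\leq p^{X^{1/10}}$.
  Write $\eta:=(\tilde\eta_1,\dots,\tilde\eta_k)$.
  For any $\beta\in\F_p^k$, put $F_a:=\beta_a\prod_{a'\neq a}x_{a'}$.
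  By Lemma~\ref{lem:basis}, there is a unique homomorphism $\rho\colon\Gamma\to G$, $\gamma\mapsto(F^\gamma,\eta(\gamma))$, with
  \[
    F^b=\sum_a\tilde\eta_a(b)F_a\qquad\text{for all }b\in B.
  \]
  For a word $w$, the group law gives $F^w(0)=\sum_a\beta_a\theta_a(w)$.
  This proves the first claim.
  The homomorphism $\rho$ is characterized by its values on the $\phi_z$, on $B_{v_0}\setminus B^*$ and on the $B_{j_a}$, and by being unramified outside $\{v_0,j_1,\dots,j_k\}$.
  This proves the second claim.

  Under the assumptions of the third claim, some power $y_a$ of an element of $B_{j_a}$ has $\eta(y_a)=e_a$, the $a$-th basis vector of $\F_p^k$.
  Since $F_a$ does not involve $x_a$, we have $\rho(y_a)=(F_a,e_a)$.
  We compute
  \[
    \rho\bigl(y_1y_2(y_2y_1)^{-1}\bigr)=\bigl((\beta_2-\beta_1)x_3\cdots x_k,\,0\bigr).
  \]
  Conjugating by $\rho(y_3\cdots y_k)$ replaces $x_a$ by $x_a+1$ for $a\geq3$.
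  So $\rho(\Gamma)$ contains an element $(F,0)$ with $F(0)=\beta_2-\beta_1\neq0$.
  Left multiplication by it adds $\beta_2-\beta_1$ to the function $(F',y)\mapsto F'(0)$.
  Hence $\be(F'(0))$ has mean zero over $\rho(\Gamma)$.

  The group $\rho(\Gamma)$ is generated by images of inertia elements, so the field cut out by $\rho$ has constant field $\F_q$.
  We apply Lemma~\ref{lem:jump} with $m=m_{j_a}$ at $j_a$, and with $m=2g_K$ at $v_0$.
  It shows that Lemma~\ref{lem:cheb} applies with $Y=O(|G|^2X)$.
  The mean in the statement is therefore $O(|G|^3Xq^{-D/2})=O(q^{-D/3})$.
\end{proof}

\subsection{Differences of the matrix}

For a function $f$ of the character \eqref{eq:chi}, with values in an abelian group, put
\[
  \Delta f:=\sum_{\omega\in\{0,1\}^k}(-1)^{k-|\omega|}f\Bigl(\chi+\sum_a\omega_a\tilde\eta_a\Bigr).
\]

\begin{lemma}\label{lem:difference}
  For $i\in I$ and $j\in J$, we have
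  \[
    \Delta M_{ij}\equiv(-\pi)^{k-1}\sum_a\bigl(\one_{j=j_a}-\one_{j=i}\bigr)\theta_a(\gamma_i)\pmod{\pi^k}.
  \]
\end{lemma}

\begin{proof}
  For $\gamma\in\Gamma$, we have $\Delta\zeta^{\chi(\gamma)}=\zeta^{\chi(\gamma)}\prod_a(\zeta^{\tilde\eta_a(\gamma)}-1)$, and $\zeta^x-1=-\pi[x]$.
  Therefore
  \begin{equation}\label{eq:delta}
    \Delta\zeta^{\chi(\gamma)}\equiv0,\qquad
    \Delta[\chi(\gamma)]\equiv(-\pi)^{k-1}\prod_a\tilde\eta_a(\gamma)\pmod{\pi^k}.
  \end{equation}
  Let $\alpha\in R^J$, and let $w=b_1\cdots b_N$ be a word.
  Then $c_{\chi,\alpha}(w)=\sum_r\zeta^{\chi(w_{r-1})}c_{\chi,\alpha}(b_r)$.
  If $b_r=\phi_z$, the $r$-th term is $\zeta^{\chi(w_{r-1})}\alpha_z$, whose difference vanishes modulo $\pi^k$.
  If $b_r\in B_j$ with $j\in S$, it is $([\chi(w_r)]-[\chi(w_{r-1})])\alpha_j$.
  By \eqref{eq:delta}, its difference is congruent to
  \[
    (-\pi)^{k-1}\alpha_{j_a}\tilde\eta_a(b_r)\prod_{a'\neq a}\tilde\eta_{a'}(w_{r-1})
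  \]
  if $j=j_a$, and to $0$ if $j$ is none of the $j_a$.
  The other terms vanish.
  By \eqref{eq:theta} and continuity, we get
  \[
    \Delta c_{\chi,\alpha}(\gamma)\equiv(-\pi)^{k-1}\sum_a\alpha_{j_a}\theta_a(\gamma)\pmod{\pi^k}
  \]
  for all $\gamma\in\Gamma$.
  The lemma now follows from \eqref{eq:matrix}, \eqref{eq:delta} and \eqref{eq:telescope}.
\end{proof}

\subsection{Exponential sums}

Let $\Psi\colon\Mat_{I\times J}(R/\pi^k)\to\mathbb C^\times$ be a homomorphism of groups.
Its \emph{leading term} is the matrix $W\in\Mat_{I\times J}(\F_p)$ such that $\Psi(\pi^{k-1}Y)=\be(\sum W_{ij}\bar Y_{ij})$ for all $Y$.

\begin{proposition}\label{prop:cancel}
  Assume that $W_{ij_1}\neq W_{ij_2}$ for some distinct $i,j_1,j_2\in S_1'$.
  Then
  \[
    \EE\bigl(\one_\cE\Psi(M)\bigr)=O\bigl(q^{-X^{1/10}/3}\bigr).
  \]
\end{proposition}

\begin{proof}
  The function $\one_\cE$ is an average of functions $\be(\lambda(\chi))$, where $\lambda$ is a linear combination of the evaluations at the $\gamma_{i'}$ with $i'\in I^*$.
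  It suffices to bound the mean of $\Phi:=\be(\lambda(\chi))\Psi(M)$ for each $\lambda$.
  As $k\leq\ell-2$, we can choose further distinct indices $j_3,\dots,j_k\in S_1'\setminus\{i,j_1,j_2\}$.

  Let $\chi_{j_a}'$ be an independent copy of $\chi_{j_a}$ at the same place, and put $\eta_a:=\chi_{j_a}'-\chi_{j_a}$.
  Apply the Cauchy--Schwarz inequality once in each of the variables $\chi_{j_a}$, as in \cite{Gow01}, and then Jensen's inequality in the other variables.
  Since $\Delta\lambda(\chi)=0$ for $k\geq2$, we obtain
  \[
    |\EE\,\Phi|^{2^k}\leq\EE\,\Psi(\Delta M).
  \]
  Set $W_{i'i'}:=0$ when $i'\notin J$.
  By Lemma~\ref{lem:difference},
  \[
    \Psi(\Delta M)=\prod_{i'\in I}\be\Bigl((-1)^{k-1}\sum_a(W_{i'j_a}-W_{i'i'})\theta_a(\gamma_{i'})\Bigr).
  \]
  Average first over $(\fp_i,\tau_i)$.
  By Lemma~\ref{lem:theta}, the factors with $i'\neq i$ do not depend on this pair, and the factor $i'=i$ has mean $O(q^{-D/3})$ unless some $\eta_a$ is zero.
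  That exception has probability $O(kq^{-D})$.
  Hence $|\EE\,\Phi|^{2^k}\ll q^{-D/3}$, and we conclude since $D/2^k\geq X^{1/10}$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
  By Subsection~\ref{subsn:model}, it suffices to treat the law of $\cC_T(L)$ in the random model, conditionally on $\cE$.
  By Proposition~\ref{prop:redei}(iii), we may replace $\cC_T(L)$ by $\coker M$.

  Fix a good matrix $N$, and let $r:=\dim\coker N$.
  Choose invertible matrices $P$ and $P'$ over $R$ such that $\bar PN\bar P'=\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$, the lower right block having size $(r+u)\times r$.
  When $\bar M=N$, write
  \[
    PMP'=\begin{pmatrix}M_{11}&M_{12}\\M_{21}&M_{22}\end{pmatrix},
    \qquad
    \Sigma(M):=M_{22}-M_{21}M_{11}^{-1}M_{12}.
  \]
  Then $\Sigma(M)$ lies in $\Lambda:=\pi\Mat_{(r+u)\times r}(R)$, and it has the same cokernel as $M$.
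  We show that it equidistributes modulo $\pi^{k_0}$.

  Let $\psi\colon\Lambda\to\mathbb C^\times$ be a nontrivial homomorphism which factors through reduction modulo $\pi^{k_0}$.
  Let $k$ be minimal such that it factors through reduction modulo $\pi^k$, so that $2\leq k\leq k_0$.
  The function $f(M):=\one_{\bar M=N}\psi(\Sigma(M))$ depends only on $M$ modulo $\pi^k$.
  Let $P_2$ consist of the last $r+u$ rows of $P$, and $P_2'$ of the last $r$ columns of $P'$.
  As $M_{12}$ and $M_{21}$ are divisible by $\pi$, we have
  \[
    f(M+\pi^{k-1}Y)=f(M)\,\psi(\pi^{k-1}P_2YP_2')=f(M)\,\be\Bigl(\sum W_{ij}\bar Y_{ij}\Bigr),
  \]
  where $W=\bar P_2^{\top}W'(\bar P_2')^{\top}$ for some nonzero matrix $W'$ over $\F_p$.
  So only homomorphisms $\Psi$ with leading term $W$ occur in the Fourier expansion of $f$.

  The matrix $W$ is nonzero, and $W^\top N=0$ and $NW^\top=0$.
  By Definition~\ref{def:good}(a), the first identity forces $W$ to have a nonzero row with index $i\in S_1'$.
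  By Definition~\ref{def:good}(b), the second identity shows that this row is not constant on $S_1'\setminus\{i\}$.
  Proposition~\ref{prop:cancel} therefore applies to each $\Psi$ which occurs.
  There are $\exp(O(\log^3X))$ of them, with coefficients of modulus at most $1$, so
  \[
    \bigl|\EE\bigl(\one_\cE f(M)\bigr)\bigr|\leq\exp(O(\log^3X))\,q^{-X^{1/10}/3}.
  \]
  The number of pairs $(N,\psi)$ is also $\exp(O(\log^3X))$.
  By Fourier inversion, and up to a total error $O(1/X)$, we may thus assume that $\Sigma(M)$ is uniform in $\Lambda$ modulo $\pi^{k_0}$, conditionally on $\cE$ and on any good value of $\bar M$.

  Let $M'$ be a Haar random $(\ell-1)\times(\ell-1-u)$ matrix over $R$.
  Conditionally on $\bar M'$, the matrix $\Sigma(M')$ defined in the same way is Haar random in $\Lambda$, now with $r=\dim\coker\bar M'$.
  By Proposition~\ref{prop:redei}(i) and (ii), the laws of $(\coker M)/\pi^{k_0}$ and $(\coker M')/\pi^{k_0}$ are therefore within $O(X^{-1/10}\log X)$ of each other.
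  If a finitely generated module $A$ satisfies $\pi^{k_0-1}(A/\pi^{k_0}A)=0$, then $A=A/\pi^{k_0}A$ by Nakayama's lemma.
  We conclude by Lemma~\ref{lem:haar}, since $p^{-\ell}$ and $p^{-k_0}$ are both $O(X^{-1/10})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Each field in $\cF_T(X)$ is cut out by $p-1$ characters, so we may count characters.
  Each ramification datum comes from at most $p^{h+1}$ of them.
  For a typical shape, Subsection~\ref{subsn:model} and Proposition~\ref{prop:redei} show that the number of characters is $p^{1-u}+o(1)$ times the number of ramification data.
  By Lemma~\ref{lem:anatomy}, the family is nonempty, and the proportion of its characters whose shape is not typical is $O(X^{-1/10})$.
  It remains to average Theorem~\ref{thm:shape} over the typical shapes.
\end{proof}

\section{An application: Jacobians of hyperelliptic curves in characteristic \texorpdfstring{$2$}{2}}\label{sn:jacobians}

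We first pass from $\Pic(L)$ to the group $\Pic^0(L)$ of rational points of the Jacobian, for any $K$ and any $p$.

\begin{corollary}\label{cor:pic0}
  For $T=\emptyset$, Theorem~\ref{thm:main} remains true with $(1-\sigma)\Pic^0(L)[p^\infty]$ in place of $\cC_T(L)$.
\end{corollary}

\begin{proof}
  If the shape is typical, then $L$ has a ramified place $\mathfrak P$ of degree prime to $p$.
  We then have $\Pic(L)\otimes\Z_p=\Pic^0(L)[p^\infty]\oplus\Z_p\mathfrak P$, and $\sigma$ fixes $\mathfrak P$, so the two modules coincide.
  The other shapes account for a proportion $O(X^{-1/10})$ of the family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperelliptic}]
  Take $K=\F_q(t)$ and $T=\emptyset$.
  The function fields of hyperelliptic curves of genus $g$ are the fields in $\cF_\emptyset(2g+2)$.
  The hyperelliptic involution $\sigma$ of $Y$ is unique, and $Y/\sigma$ is isomorphic to the projective line.
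  So each curve $Y$ occurs $2|\mathrm{PGL}_2(\F_q)|/|\Aut Y|$ times in this family, which gives the weighting in the statement.
  Finally, $R=\Z_2$ and $\sigma$ acts as $-1$ on $\Pic^0(L)=\Jac(Y)(\F_q)$.
  The result is thus a special case of Corollary~\ref{cor:pic0}.
\end{proof}

\end{document}
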